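# Price's law with an exponentially small error for the Teukolsky equation in Kerr spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the late-time behaviour of solutions to the Teukolsky equation up to an exponentially small error, for every spin $s\in\frac12\mathbb Z$ and every subextreme Kerr spacetime. A solution with smooth, compactly supported data differs from a Laplace integral of separated solutions by $O(r^{-1}e^{-\gamma\tau})$, uniformly from the event horizon to null infinity. The amplitudes in this integral are convergent power series in $\nu$ and $\nu^2\log\nu$. At bounded radius and on null infinity, Price's law is therefore the first term of a series that is exponentially accurate when truncated at an order proportional to $\tau$. At bounded radius and for $|s|\ne\frac12$, we compute the leading logarithms of this series to all orders and show that it generically diverges.

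## 1. Introduction

Consider a Kerr spacetime with mass $M$ and specific angular momentum $a$, where $|a|<M$. Put $\Delta=r^2-2Mr+a^2$ and let $r_+$ be its larger root. We use ingoing Eddington–Finkelstein coordinates $(v,r,\theta,\tilde\phi)$, which are regular on the future event horizon $\mathcal H^+=\{r=r_+\}$.

Let $\tau=v-h(r)$ be a hyperboloidal time function. Its level sets $\Sigma_\tau$ are spacelike, and $h-2r-4M\log r$ is a smooth function of $1/r\in[0,1/r_+]$. Future null infinity $\mathcal I^+$ is reached as $r\to\infty$ at fixed $\tau$.

### 1.1. Main results

Let $s\in\frac12\mathbb Z$ and $\mathfrak s=|s|$. In the horizon-regular normalization of Ma–Zhang [MZ], the spin $s$ component $\psi$ solves the Teukolsky master equation (TME) $\mathbb T_s\psi=0$, where
$$
\begin{aligned}
\mathbb T_s={}&\Delta\partial_r^2+\big((1-s)\Delta'+2(r^2+a^2)\partial_v+2a\partial_{\tilde\phi}\big)\partial_r+2(1-2s)r\partial_v\\
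&+\eth\eth'+2a\partial_v\partial_{\tilde\phi}+a^2\sin^2\theta\,\partial_v^2-2ias\cos\theta\,\partial_v .
\end{aligned}\tag{1.1}
$$
The spherical operator $\eth\eth'$ has eigenvalues $-(\ell+s)(\ell-s+1)$, with $\ell\in\mathfrak s+\mathbb N$ and $\mathbb N=\{0,1,\dots\}$.

**Theorem 1.1 (Exponentially accurate asymptotics).** Let $|a|<M$ and $s\in\frac12\mathbb Z$. There are $\gamma,c_*>0$, depending only on $M,a,s$, with the following property. Let $\psi$ solve the TME with smooth, compactly supported data on $\Sigma_{\tau_0}$, $\tau_0\geq1$; the support may meet $\mathcal H^+$. Let $j\in\mathbb N$ and $R>r_+$. Then there is a constant $C$ such that the following hold for $\tau\ge\tau_0+1$.

1. For all $r\ge r_+$,
$$|\partial_\tau^j(\psi-\mathcal T)|\le Cr^{-1}e^{-\gamma\tau},\tag{1.2}$$
where
$$\mathcal T=\sum_{\ell\ge\mathfrak s}\sum_{|m|\le\ell}e^{im\tilde\phi}\int_0^\gamma e^{-\nu v}\,\nu^{2\ell+2}\,\mathbb Q_{\ell m}(\nu,\nu^2\log\nu)\,u_{\ell m}(r;\nu)S_{\ell m}(\theta;\nu)\,d\nu .\tag{1.3}$$
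Here $e^{-\nu v}e^{im\tilde\phi}u_{\ell m}S_{\ell m}$ are the separated solutions that are smooth on $\mathcal H^+$, normalized holomorphically in $\nu$. The functions $\mathbb Q_{\ell m}$ are holomorphic on a common bidisc about $0\in\mathbb C^2$.

2. There are polynomials $\mathsf P_n$ of degree at most $\lfloor n/2\rfloor$, with coefficients depending on $(r,\theta,\tilde\phi)$, and polynomials $\mathsf P_n^{\mathcal I}$ of degree at most $n$, with coefficients depending on $(\theta,\tilde\phi)$, such that
$$\psi\sim\sum_{n\ge0}\frac{\mathsf P_n(\log\tau)}{\tau^{2\mathfrak s+3+n}}\quad(r_+\le r\le R),\qquad r\psi|_{\mathcal I^+}\sim\sum_{n\ge0}\frac{\mathsf P^{\mathcal I}_n(\log\tau)}{\tau^{\mathfrak s-s+2+n}}.\tag{1.4}$$
For every $N\le c_*\tau$, the remainder after $N$ terms of either series, and its $j$-th time derivative, are bounded by $C2^{-N}$. Thus $N=\lfloor c_*\tau\rfloor$ gives an exponentially small error.

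3. If $\mathfrak s\ne\frac12$, the coefficient of $\log^k\tau$ in $\mathsf P_{2k}(\log\tau)$ is
$$\frac{(2\mathfrak s+2+2k)!}{(2\mathfrak s+2)!\,k!}\,(-M^2)^k\,G_{\mathfrak s}^{(k)}(0)\,\mathsf P_0,\tag{1.5}$$
where
$$G_0(\xi)=\Big(\cosh\tfrac{14}3\xi-\tfrac{11}7\sinh\tfrac{14}3\xi\Big)^{-2},\qquad G_{\mathfrak s}(\xi)=\exp\frac{4(12\mathfrak s^2+24\mathfrak s+11)\,\xi}{(\mathfrak s+1)(2\mathfrak s+1)(2\mathfrak s+3)}\quad(\mathfrak s\ge1).$$
At every point where $\mathsf P_0\ne0$, the degree of $\mathsf P_{2k}$ is exactly $k$, and the first series in (1.4) diverges for almost every $\tau$.

**Remark 1.2.**

- *(Relation to Price's law.)* By uniqueness of asymptotic expansions, $\mathsf P_0$ is the coefficient computed in [MZ, Mi], which does not vanish identically for generic data. Those works bound the remainder by $\tau^{-\varepsilon}$ times the leading rate.
- *(Universality.)* The ratio of (1.5) to $\mathsf P_0$ is independent of $a$, of the data and of the point. For $\mathfrak s=2$, the coefficient of $\tau^{-9}\log\tau$ is $-\frac{3424}{15}M^2\mathsf P_0$.
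- *(No intermediate rates.)* If $\psi$ decays faster than every power at a fixed spatial point, then it decays exponentially there.
- *(Scope.)* The rate $\gamma$ is not explicit, and no uniformity as $|a|\to M$ is claimed. In the region $r\sim\tau$ the solution is described by (1.2)–(1.3) rather than by a series.

Power tails were predicted by Price [P] and traced to a branch cut of the Green function by Leaver [L]. For the scalar field on Kerr, the leading term was established by Hintz [H] and Angelopoulos–Aretakis–Gajic [AAG2]. A first logarithmic correction in spherical symmetry appears in [AAG1].

Ma–Zhang [MZ] obtained the global leading term for $\mathfrak s=0,1,2$. For $\mathfrak s=1,2$ they assume either slow rotation or an energy and Morawetz estimate. Millet [Mi] removed this assumption and covered all spins, and Shlapentokh-Rothman–Teixeira da Costa [ST] proved boundedness and decay for $\mathfrak s=1,2$ and $|a|<M$.

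Beyond leading order, Casals–Kavanagh–Ottewill [CKO] and Casals–Kavanagh–Neef–Ottewill [CKNO] computed several orders of the branch cut contribution to individual modes, including the first logarithms. For $s=0$, Stucker [S] continued the cutoff resolvent and proved resonance-free regions at high and low frequency; see also [GW]. For general spin, exponential decay of the contribution away from the cut is recorded as an expectation in [CKNO, footnote 8]. Estimate (1.2) proves it for the sum of all modes and up to $\mathcal I^+$.

### 1.2. Method of the proof

We use two known results on the TME: boundedness [Mi] and real mode stability [AMPW, T].

#### 1.2.1. High frequencies

We bound the radial Green operator polynomially in a strip around the real frequency axis, uniformly up to $\mathcal I^+$. Trapping reduces to Weber's equation. The spin-dependent imaginary part of the potential vanishes to leading order at the trapped radius, so all spins are treated together.

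#### 1.2.2. Low frequencies

Continuing the outgoing solution around zero frequency is equivalent to continuing it around $r=\infty$. All logarithms therefore come from one $2\times2$ monodromy matrix. On a circle of radius comparable to $\sqrt{\ell+1}$, this matrix is close to $\pm1$ uniformly in $\ell$. This gives a domain of convergence common to all modes.

#### 1.2.3. Comparison and relation to previous works

The link between monodromy and the renormalized angular momentum of Mano–Suzuki–Takasugi [MST] is known [CLMR, N]. It has been used to resum frequency-space logarithms for single modes [CSZ, G]. The factorized form of the jump across the cut goes back to [L, CKO]. Convergent expansions in powers and logarithms are known for other operators [MS].

We take from Dyatlov [D] the use of a contour integral to separate variables at complex frequency. The shape of the potential in Lemma 4.3 is familiar from [DRS]. The contributions here are the estimates uniform in the modes and up to $\mathcal I^+$, and their time-domain consequences.

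### 1.3. Outlook

It would be interesting to optimize $\gamma$ and to move the contour past quasinormal frequencies. Noncompactly supported data, which [MZ] allow, are not treated here.

**Overview of the paper.** Section 2 contains conventions and an ODE lemma. Section 3 derives the radial equations. Sections 4 and 5 treat high and low frequencies, and Section 6 proves Theorem 1.1.

## 2. Geometry and preliminaries

### 2.1. General conventions

Set $d=\sqrt{M^2-a^2}$, $x=r-M$ and $z=r-r_+$, so that $\Delta=x^2-d^2=z(z+2d)$. The frequency is $\omega$. We regard $\sigma=-i\omega$ as a point of the logarithmic cover, so the two sides of the branch cut are $\arg\sigma=\pm\pi$. Constants may depend on $M,a,s,h$.

### 2.2. Elementary analytic estimates

We use the Liouville–Green approximation [O] in the following form. Let $y''+Qy=0$ along a path on which $Q\ne0$, and fix a branch $p=\sqrt{-Q}$. Define $\mathsf a$ and $\rho$ by
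$$y=p^{-1/2}\mathsf a(1+\rho),\qquad y'+\frac{p'}{2p}y=p^{1/2}\mathsf a(1-\rho).$$
With $\mathcal E=\frac12p^{-1/2}(p^{-1/2})''$, one has
$$\frac{\mathsf a'}{\mathsf a}=p-\mathcal E(1+\rho),\qquad\rho'=-2p\rho+\mathcal E(1+\rho)^2,\qquad|\mathcal E|\lesssim\frac{|Q''|}{|Q|^{3/2}}+\frac{|Q'|^2}{|Q|^{5/2}}.\tag{2.1}$$
As long as $|\rho|\le1$, it follows that
$$|\rho(t)|\le|\rho(t_0)|e^{-2\Re\int_{t_0}^tp}+4\int_{t_0}^te^{-2\Re\int_{t'}^tp}|\mathcal E(t')|\,|dt'|.\tag{2.2}$$

Consider a sequence of equations $y''+(\mu^2q+\mu q_1)y=0$ on $[0,1]$. Assume that $\mu\to\infty$, that $q$ is real and converges to $\bar q$ in $C^2$, and that $q_1$ is bounded in $C^2$. Where $\bar q>0$, we call $y$ a *wave of sign $\pm$* if $y'/y=\pm i\mu\sqrt q+O(1)$. Equivalently, $\rho=O(\mu^{-1})$ for the corresponding branch.

**Lemma 2.1.**

(a) If $\bar q>0$, a wave at $0$ is a wave of the same sign at $1$.

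(b) If $\bar q<0$ and $|\rho(0)|\le\frac12$ for the branch $\Re p>0$, then $y'/(\mu y)\to\sqrt{-\bar q}$ at $1$.

(c) The conclusion of (b) also holds if $\bar q$ changes from positive to negative at a single simple interior zero and $y$ is a wave at $0$.

In each case $|y(1)|\gtrsim|y(0)|\exp\int_0^1\mu\sqrt{\max(-q,0)}$.

*Proof.* In (a) and (b), $\mathcal E=O(\mu^{-1})$ and $p=\mu\sqrt{-q}+O(1)$. The claims follow from (2.1) and (2.2).

For (c), let $t$ be $\mu^{2/3}$ times the signed distance from the zero of $q$. On $|t|\ge T$ we have $\int|\mathcal E|\lesssim T^{-3/2}$ and $\int|p-\mu\sqrt{-q}|\lesssim1$. Hence $\rho$ is small at $t=-T$ if $T$ is large.

After normalization, any subsequence has a further subsequence converging to a solution of a real Airy equation in $t$. The limit has $\Im(\bar yy')\ne0$, so it is not a multiple of the decaying Airy function. Therefore $|\rho|\le\frac14$ at some large positive $t$ for the branch $\Re p>0$. We continue from there as in (b). ∎

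## 3. System of equations

### 3.1. Fourier transform of the TME

Multiply $\psi$ by a cutoff in $\tau$ that rises from $0$ to $1$ shortly after $\tau_0$. We may then assume that $\psi$ vanishes in the past and that $\mathbb T_s\psi=f$, with $f$ smooth and compactly supported. Enlarge $R$ so that $f$ is supported in $\{r<R\}$.

**Theorem 3.1 (Millet [Mi, Theorem 1.1]).** For $|a|<M$ and $s\in\frac12\mathbb Z$, every such $\psi$ is bounded on $\{r\ge r_+\}$.

Millet proves decay, but we need only this consequence.

**Lemma 3.2.** On bounded ranges of $r\geq r_+$, all derivatives of $\psi$ are $O(e^{\epsilon v})$ for every $\epsilon>0$.

*Proof.* The operators $\partial_v$, $\partial_{\tilde\phi}$ and the second line of (1.1) commute with $\mathbb T_s$. Theorem 3.1 and elliptic regularity on spheres therefore bound all tangential derivatives.

Let $\mathfrak g_k\ge0$ be the infimum of the nonnegative exponential rates that bound all tangential derivatives of $\partial_r^{\le k}\psi$. Thus $\mathfrak g_0=0$. Differentiating the TME expresses
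$$\big(\Delta\partial_r+2(r^2+a^2)\partial_v+2a\partial_{\tilde\phi}+(k+1-s)\Delta'\big)\partial_r^{k+1}\psi$$
through such derivatives at late times. Integrating this transport equation shows that every $\mathfrak g_k$ is finite, and that $\mathfrak g_{k+1}=\mathfrak g_k$ when $k+1\ge s$. Interpolation in $r$ gives $\mathfrak g_k\le\frac kn\mathfrak g_n$ for $n\geq k$. Now let $n\to\infty$. ∎

For $\Im\omega>0$, the transform $\hat\psi=\int e^{i\omega v}\psi\,dv$ is thus smooth up to $r_+$ and is $O(e^{-h\Im\omega})$. Its azimuthal modes, $m\in s+\mathbb Z$, solve $\mathcal P(\omega,am,\mathcal A)\hat\psi_m=\hat f_m$, where
$$
\begin{aligned}
\mathcal P(\omega,\alpha,\Lambda)&=\Delta\partial_r^2+\big((1-s)\Delta'-2iK\big)\partial_r-2i\omega(1-2s)r-\Lambda,\qquad K=(r^2+a^2)\omega-\alpha,\\
\mathcal A(\omega)&=-\eth\eth'+a^2\omega^2\sin^2\theta+2as\omega\cos\theta-2am\omega .
\end{aligned}
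$$
The potential of $\mathcal A$ is $\big(a\omega\sin\theta-\frac{m+s\cos\theta}{\sin\theta}\big)^2+4as\omega\cos\theta+s$. For real $\omega$, its eigenvalues therefore satisfy
$$\Lambda\ge(|m|-\mathfrak s-|a\omega|)_+^2-C(1+|\omega|).\tag{3.1}$$

### 3.2. Alternative forms of the radial equation

We treat $\omega,\alpha,\Lambda$ as independent complex parameters with $|\Im\omega|,|\Im\alpha|\le1$. Put $H=1+|\omega|+|\Lambda|^{1/2}$ and $K_+=K(r_+)$.

The substitution $y=\Delta^{(1-s)/2}\exp\big(-i\int_{3M}^rK/\Delta\big)u$ turns $\mathcal Pu=0$ into
$$y''+Qy=0,\qquad Q=\frac{K^2-\Lambda\Delta}{\Delta^2}+\frac{2is(2\omega r\Delta-xK)}{\Delta^2}+\frac{d^2-s^2x^2+s\Delta}{\Delta^2}.\tag{3.2}$$
The function $\tilde y=x^{-1/2}y$ solves $(x\partial_x)^2\tilde y=F\tilde y$, where $F=\frac14-x^2Q=\sum_{k\le2}F_kx^k$ for $|x|>d$. Expanding gives
$$
\begin{gathered}
F_2=-\omega^2,\qquad F_1=-2\omega(2M\omega+is),\qquad F_0=\Lambda+(s-\tfrac12)^2+2\alpha\omega-8M^2\omega^2,\\
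F_{-1}=-2(2M\omega-is)\big((M^2+a^2)\omega-\alpha\big)-8Md^2\omega^2,\qquad F_{-2}|_{\omega=0}=d^2(\Lambda+2s^2-s-1)-\alpha^2.
\end{gathered}\tag{3.3}
$$
With $\zeta=\sigma x$ and $\eta=2iM\omega-s$, this reads
$$F=\zeta^2-2\eta\zeta+\sum_{k\ge0}F_{-k}(\sigma/\zeta)^k.$$

There is a unique solution $Y(\zeta)\sim e^{-\zeta}\zeta^\eta$ of (3.2) as $\zeta\to\infty$ in $|\arg\zeta|\le\pi$ [O, Chapter 7]. At fixed $\zeta$ it is holomorphic in the parameters, *including at $\omega=0$*, because the coefficients are. The outgoing solution is $y_+(x)=Y(\sigma x)$, and $u_+$ is the corresponding solution of $\mathcal Pu=0$. For $r\ge3M$ we have
$$|re^{-i\omega h}u|\sim|e^{-i\omega x}x^{-\eta}y|.\tag{3.4}$$

### 3.3. Solutions smooth at the horizon

Let $\mathsf c=1-s-iK_+/d$. Fix an integer $J>1+\sup|\Re\mathsf c|$ and put $D=\mathsf c(\mathsf c+1)\cdots(\mathsf c+J-1)$. A direct computation gives
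$$
\begin{gathered}
\mathcal Pz^n=2dn(n-1+\mathsf c)z^{n-1}+\mathsf d_nz^n-2i\omega(n+1-2s)z^{n+1},\\
\mathsf d_n=n(n+1-2s)-2i\omega r_+(2n+1-2s)-\Lambda .
\end{gathered}\tag{3.5}
$$

**Lemma 3.3.**

(a) There is a smooth solution $u_-$ of $\mathcal Pu=0$ with $u_-(r_+)=D$, holomorphic in the parameters. Either it spans the smooth solutions, or it is zero and all solutions are smooth.

(b) If $D\ne0$ and $f$ is smooth, there is a unique smooth $u_f$ with $\mathcal Pu_f=f$ and $u_f(r_+)=0$. The product $Du_f$ extends holomorphically across $D=0$.

(c) If $|D|\gtrsim1$, $|\alpha|\lesssim H$ and $H$ is large, then for $z\le H^{-3}$,
$$u_-=D(1+O(H^{-1})),\qquad|u_f|+|u_f'|\lesssim H^{2J+2}\|f\|_{C^J}.$$

*Proof.* Formula (3.5) determines the Taylor polynomial of degree $J$ from its constant term. All denominators divide $D$, and under the assumptions of (c) each step costs a factor $O(H^2)$.

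Let $\varpi=\Delta^{-s}\exp(-2i\int K/\Delta)$, so that $|\varpi|\sim z^{\Re\mathsf c-1}$. The Taylor remainder $w$ solves a Volterra equation
$$w'=\frac1{\varpi\Delta}\int_0^z\varpi\big(g+O(H^2)w\big),\qquad g=O(z^J).$$
Iteration converges among functions that are $O(z^{J+1})$, and it preserves smoothness and holomorphy. It is a uniform contraction for $z\le H^{-3}$. This proves existence, (b) and (c).

If $\mathsf c=1-n$ with $1\le n\le J$, the $n$-th step becomes a condition $\mathsf p\,u(r_+)=0$, and the coefficient of $z^n$ is free. In this case $u_-$ is a nonzero multiple of $\mathsf p\,(z^n+\cdots)$, which gives the alternative in (a). ∎

**Lemma 3.4.** Let $u_*$ be a holomorphic family of solutions on $r>r_+$, linearly independent of $u_-$. For smooth $f$ supported in $r<R$, there is a unique smooth solution of $\mathcal Pu=f$ that is proportional to $u_*$ for $r>R$. It is holomorphic in the parameters.

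*Proof.* Uniqueness follows from Lemma 3.3(a). For $D\ne0$, add a suitable multiple of $u_-$ to $u_f$. Then $Du$ extends holomorphically. Where $D=0$, it is a smooth homogeneous solution proportional to $u_*$, so it vanishes. The zeros of $D$ are simple in $\omega$, and hence $u$ is holomorphic. ∎

For $u_*=u_+$ we denote this solution by $\mathcal Gf$. It is defined whenever the Wronskian $W=W(y_-,y_+)$ is nonzero.

**Theorem 3.5 (Real mode stability [AMPW], [T, Theorem 1.1]).** Let $\omega\in\mathbb R\setminus\{0\}$ and $\alpha=am$, and let $\Lambda$ be an eigenvalue of $\mathcal A(\omega)$. Then $u_+$ is not smooth up to $r_+$.

By Lemma 3.3(a), this says that $W\neq0$ at these parameters.

## 4. High-frequency estimates

**Definition 4.1.** Given $\gamma_0,C_0>0$, a triple $(\omega,\alpha,\Lambda)$ with $\omega\ne0$ is *admissible* if
$$|\Im\omega|,|\Im\alpha|\le\gamma_0,\quad|\Im\Lambda|\le\gamma_0H,\quad\Re\Lambda\ge-C_0H,\quad|\alpha|\le a^2|\omega|+|a||\Lambda|^{1/2}+C_0H^{1/2}.$$
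We also require $|\arg\sigma|\le\pi$, relaxed to $|\arg\sigma|\le2\pi$ when $|\omega|\le1$.

**Proposition 4.2.** There is $\gamma_0>0$ such that, for every $C_0$, one has $W\ne0$ at all admissible triples with $H$ large. For every $R$ there are $N,H_1$ such that, if also $\alpha$ is real and $H\ge H_1$, then
$$\sup_{r_+\le r\le R}|re^{-i\omega h}\mathcal Gf|\le H^N\|f\|_{C^J}\tag{4.1}$$
for all smooth $f$ supported in $r<R$. If $|\arg\sigma|\le\pi$, the supremum may be taken over all $r\ge r_+$.

### 4.1. The limiting potential

Take a sequence of admissible triples with $H\to\infty$. Along a subsequence, $(\omega/H,\alpha/H,\Lambda/H^2)$ converges to a real triple $(\bar\omega,\bar\alpha,\bar\Lambda)$. Throughout this section bars denote limits. These lie in the compact set
$$\bar\Lambda\ge0,\qquad|\bar\omega|+\bar\Lambda^{1/2}=1,\qquad|\bar\alpha|\le a^2|\bar\omega|+|a|\bar\Lambda^{1/2}.$$
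Write $Q=Q_0+Q_1$ with $Q_0=((\Re K)^2-\Delta\Re\Lambda)/\Delta^2$, and let $\bar Q=\lim H^{-2}Q_0$.

**Lemma 4.3.** Exactly one of the following holds on $(r_+,\infty)$.

(I) $\bar Q>0$ and $\bar\omega\bar K_+>0$.

(II) $\bar Q\ge0$ has a single zero $r_0$, $\bar Q''(r_0)>0$, and $\bar\omega\bar K_+>0$. Moreover $2\bar\omega r\Delta-x\bar K=0$ at $r_0$.

(III) $\{\bar Q<0\}$ is a nonempty interval $(r_1,r_2)$, and $\bar Q>0$ outside its closure. Here $r_1=r_+$ exactly when $\bar K_+=0$, and $r_2=\infty$ exactly when $\bar\omega=0$. Any other endpoint is a simple zero.

The parameters in case (II) form a compact set.

*Proof.* We have $\Delta\bar Q=\Omega^2-\bar\Lambda$ with $\Omega=\bar K/\sqrt\Delta$, and
$$\Delta^{3/2}\Omega'=2\bar\omega r\Delta-x\bar K=x(\bar\omega\,\mathsf n-\bar K_+),\qquad\mathsf n=2r\Delta/x-r^2+r_+^2.$$
The function $\mathsf n$ increases from $0$ to $\infty$, since $\mathsf n'=2\Delta/x+2rd^2/x^2>0$.

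If $\bar\omega\bar K_+>0$, then $|\Omega|$ tends to infinity at both ends and has one critical point, a nondegenerate minimum. Comparing the minimum with $\bar\Lambda^{1/2}$ gives the three cases.

Otherwise, either $\Omega\equiv0$ or $\Omega'$ never vanishes, and in both situations $\inf|\Omega|=0$. Also $\bar\Lambda>0$, because $\bar\Lambda=0$ would force $\bar\omega\bar K_+\ge r_+^2$. This is case (III). Finally, (I) and (III) are open conditions. ∎

### 4.2. The outgoing solution at large angular momentum

**Lemma 4.4.** Let $\epsilon>0$ be small and $L\ge\mathfrak s+\frac12$. Suppose that $|\omega|\le\epsilon L$, $|\alpha|\lesssim L$ and $|F_0-L^2|\le\epsilon L^2$. Then, with $C$ independent of $\epsilon$ and $L$,
$$\Big|\frac{x\tilde y_+'}{\tilde y_+}+L\Big|\le C\epsilon L\qquad\text{for }|x|\ge\epsilon^{-1},\quad|\zeta|\le\epsilon L,\quad|\arg\zeta|\le2\pi.$$

*Proof.* The function $V=-x\tilde y_+'/\tilde y_+$ solves $\zeta\partial_\zeta V=V^2-F$. First let $\zeta>0$. The model potential $F^0=\zeta^2+2s\zeta+L^2$ is at least $(\zeta^2+L^2)/(2\mathfrak s+1)$. Hence $|F-F^0|\le\epsilon'F^0$ for $|x|\ge\epsilon^{-1}$, where $\epsilon'=C\epsilon$.

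The decaying solution of the model gives a Riccati solution $V_0>0$, with $V_0=\zeta+s+\frac12+o(1)$ at infinity. The differences $e_\pm=V_0-(L\pm\zeta)$ satisfy
$$\zeta e_\pm'=(V_0+L\pm\zeta)e_\pm\pm\big(2(L\mp s)-1\big)\zeta .$$
A positive value of $e_+$ would make $e_+$ unbounded. A negative value of $e_-$ at some $\zeta<L$ would give $V_0(L)<0$. Thus $|V_0-L|\le\zeta$.

The quantity $|V-V_0|-\epsilon'V_0$ is negative for large $\zeta$. At any zero, its $\zeta\partial_\zeta$ derivative is at least $\epsilon'(1-\epsilon')V_0^2>0$. It therefore stays negative as $\zeta$ decreases.

For general $\zeta$, start at the positive point $\zeta_1=|\zeta|e^{|\arg\zeta|}$ and follow the spiral $\zeta_1e^{-(1\pm i)t}$. Along it, $e=V-L$ satisfies
$$\partial_te=-(1\pm i)\big(2Le+e^2+O(\epsilon L^2)\big).$$
A disc $|e|\le C\epsilon L$ is invariant, which proves the lemma. ∎

### 4.3. Proof of Proposition 4.2

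We first prove that $W\neq0$, and prove (4.1) when $|D|\gtrsim1$, allowing complex $\alpha$. By contradiction, it suffices to do so along a subsequence of any sequence as in Section 4.1. Constants, including $N$, may therefore depend on the sequence. Only $\gamma_0$ must be uniform.

Fix a large $R_1>R$, and let $I=[r_++\frac12H^{-3},R_1]$. Put
$$\kappa=\sqrt{\max(-Q_0,0)},\qquad\mathsf k^2=|Q_0|+z^{-2},\qquad\mathcal N[y]^2=\mathsf k|y|^2+\mathsf k^{-1}|y'|^2 .$$
The first three steps show that
$$|W|\ge H^{-N}\,\mathcal N[y_-](\min I)\;\mathcal N[y_+](R_1)\,\exp\int_I\kappa>0.\tag{4.2}$$

**Step 1. The horizon.** Let $\mu=1+|K_+|$, $\varrho=\mu^2/H^2$ and $z=\varrho w$. For $r\leq R_1$, we have $|Q_1|\lesssim\mu z^{-2}+Hz^{-1}$.

Suppose that $\mu\to\infty$. For complex $|w|\le w_0$ with $w_0$ small,
$$z^2Q=(K_+/2d)^2\big(1+O(w_0)+O(\mu^{-1})\big).$$
In the variable $w$, choose the branch $p\approx-iK_+/(2dw)$. Follow the spiral
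$$\log w=\log w_0+(1+i\operatorname{sgn}\Re K_+)t,\qquad-\infty<t\le0.$$
Along it, $\Re(p\,dw)\gtrsim\mu|dw/w|$ and $|\mathcal E|\lesssim(\mu|w|)^{-1}$. Since $wy_-'/y_-\to\mathsf c/2$ as $w\to0$, the initial value of $\rho$ is $O(\mu^{-2})$. By (2.2), $y_-$ is a wave of sign $-\operatorname{sgn}\Re K_+$ at $w_0$.

If $\bar K_+\ne0$, this point stays a fixed distance from the horizon. If $\bar K_+=0$, the equation in $w$ has the form of Lemma 2.1, with $\bar q=(1-2d\bar\Lambda w)/(4d^2w^2)$. Part (c) of that lemma gives $|\rho|\le\frac14$ at a large fixed $w_1$, for the branch $\Re p>0$.

Suppose instead that $\mu$ is bounded. We may assume that $\mu$ and $\mathsf c$ converge. The equation $\mathcal Pu=0$ tends to $wu''+\mathsf cu'=\kappa_0u$, where $\kappa_0=\mu^2\bar\Lambda/(2d)>0$. By the construction in Lemma 3.3, $u_-$ tends to
$$\Gamma(\mathsf c+J)\sum_{n\ge0}\frac{(\kappa_0w)^n}{n!\,\Gamma(n+\mathsf c)}=\Gamma(\mathsf c+J)(\kappa_0w)^{(1-\mathsf c)/2}I_{\mathsf c-1}(2\sqrt{\kappa_0w}).$$
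This Bessel function grows exponentially, so again $|\rho|\le\frac14$ at a large $w_1$.

In both cases with $\bar K_+=0$, we continue over $w_1\varrho\le z\le z_1$, with $z_1$ small and fixed. There $-Q_0\sim H^2/z$ and $\Re p>0$, and
$$\int|\mathcal E|\lesssim w_1^{-1/2},\qquad\int|p-\kappa|\lesssim\int\frac{|Q_1|}\kappa\lesssim1.$$
Thus $y_-$ reaches $z_1$ with $|\rho|\le\frac12$, and $|\mathsf a|$ has grown by a factor comparable to $\exp\int\kappa$.

**Step 2. Infinity.** Let $A$ be large. For $|\zeta|\ge AH/2$, in the variable $\zeta$,
$$p=-1+\eta/\zeta+O(H^2|\zeta|^{-2}),\qquad|\mathcal E|\lesssim H|\zeta|^{-3}.$$
For $|\zeta|\geq AH$ and $0\le\pm\arg\zeta\le\pi$, integrate inwards along $\zeta+e^{\pm i\pi/4}\mathbb R_+$. Then (2.2) gives $\rho=O(H^{-1})$ for $y_+$. We claim that $\Phi=e^{-i\omega x}x^{-\eta}y_+$ satisfies
$$\sup_{r\ge R_1}|\Phi|\lesssim|\Phi(R_1)|\qquad(|\arg\sigma|\le\pi).\tag{4.3}$$

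If $\bar\omega\ne0$, choose $R_1$ in the region $|\zeta|\geq AH$. Then $y_+$ is a wave of sign $\operatorname{sgn}\bar\omega$ at $R_1$. The function $\sqrt Q-\sqrt{Q_0}$ is uniformly bounded and holomorphic near $x=\infty$, and $\sqrt{Q_0}$ is real for real $x$. Hence $\Re(\sigma p)=\Re(i\omega+\eta/x)+O(x^{-2})$, and (2.1) gives (4.3).

If $\bar\omega=0$, apply Lemma 4.4 with $L=(\Re\Lambda)^{1/2}$. It gives $|\rho|\le\frac12$ at $R_1$ for the branch that grows inwards. It also gives $x\partial_x\log|\Phi|\le-L/2$ up to $x_1=\epsilon L/|\omega|$.

Beyond $x_1$, the function $|\Phi|$ grows by at most $e^{CL}$. This follows from Grönwall's inequality on $\epsilon L\le|\zeta|\le AH$, where the equation in $\zeta$ has bounded coefficients, and from (2.1) afterwards. Since $x_1\to\infty$, the earlier decay dominates this growth, and (4.3) follows.

**Step 3. Matching.** In case (I), Lemma 2.1(a) carries $y_-$ and $y_+$ to a common point, where they are waves of opposite signs. In case (III), parts (b) and (c) carry them to any fixed point of $(r_1,r_2)$ below $R_1$, where
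$$y_\mp'/(Hy_\mp)\to\pm\sqrt{-\bar Q}.\tag{4.4}$$
In both cases $|W|\gtrsim H|y_-y_+|$ at that point.

In case (II), take $\bar\omega>0$; the other sign is symmetric. Let $r_*\to r_0$ be the local minimum point of $Q_0$, and put
$$\varsigma^4=\tfrac12Q_0''(r_*),\qquad t=\varsigma(r-r_*),\qquad E=\varsigma^{-2}Q_0(r_*).$$
By (3.2) and Lemma 4.3,
$$\varsigma^{-2}|Q_1|\le C\big(\gamma_0+|r-r_0|+o(1)\big),$$
with $C$ uniform over the compact family (II). We fix $\gamma_0$ so that this is at most $\frac14$ in a fixed neighbourhood of $r_0$.

At the ends of a small such neighbourhood, $|t|\sim H^{1/2}$, and Lemma 2.1(a) gives $\rho=O(t^{-2})$. Inside it, for $|t|\ge T(1+|E|)^{1/2}$ with $T$ large, we have $|\Re p|\le1/(4|t|)$ and $|\mathcal E|\lesssim|t|^{-3}$. Hence (2.2) gives
$$|\rho(t)|\lesssim t^{-2}+\int_{|t|}^\infty(t'/|t|)^{1/2}t'^{-3}dt'\lesssim t^{-2}.\tag{4.5}$$
This holds for $y_+$ when $t>0$ and for $y_-$ when $t<0$.

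If $|E|\to\infty$, rescale $t$ by $|E|^{1/2}$. Lemma 2.1 applies with $\mu=|E|$ and $\bar q=t^2\pm1$, and we conclude as in case (I) or (III).

If $E$ is bounded, the normalized $y_\pm$ converge along a subsequence to solutions of $y''+(t^2+E_\infty)y=0$, with $|\Im E_\infty|\le\frac14$. Condition (4.5) determines each limit up to a factor, since two solutions satisfying it have Wronskian $O(|t|^{-3/2})$.

The limits are therefore the Weber functions that decay along $\pm e^{i\pi/4}\mathbb R_+$, whose classical expansions satisfy (4.5). If they were dependent, $iE_\infty$ would be an eigenvalue of $-\partial_w^2+w^2$ on $L^2(\mathbb R)$. This is impossible because $|\Im E_\infty|<1$.

In every case, therefore, $|W|\ge H^{-N}\mathcal N[y_-]\mathcal N[y_+]$ at the matching point. On the way there, both solutions have gained $\exp\int\kappa$ up to powers of $H$.

The pieces of $I$ not covered by these growth bounds have $\int\kappa=O(1)$. They are controlled by the general estimate
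$$\mathcal N[y](r')\le H^N\,\mathcal N[y](r)\,\exp\Big|\int_r^{r'}\kappa\Big|\qquad(r,r'\in I).\tag{4.6}$$
To prove (4.6), differentiate to obtain
$$|(\log\mathcal N)'|\le\kappa+\frac{|\mathsf k'|+z^{-2}+|Q_1|}{2\mathsf k}.$$
The last term has integral $O(\log H)$. Indeed, $\mathsf k^2$ is piecewise rational of bounded degree and $z^{-1}\le\mathsf k\le H^N$, which handles the terms without $Q_1$. For the remaining term:

- On $w\le w_0$, we have $|Q_1|/\mathsf k\lesssim z^{-1}$.
- If $\bar K_+=0$, the region $w_0\varrho\le z\le z_1$ contributes $O(1)$, by Step 1 and because the turning point is simple.
- Elsewhere $|Q_1|\lesssim H$ and the zeros of $\bar Q$ have order at most two, which gives $O(\log H)$.

This proves (4.6), and with it (4.2).

**Step 4. The Green operator.** By (4.2) and (4.6), $|y_-(r)y_+(r')/W|\le H^N$ for $r\le r'$ in $I$. The factor relating $u$ to $y$, and its inverse, are polynomially bounded on $I$.

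Subtract $\chi u_f$ from $\mathcal Gf$, where $\chi$ is a cutoff equal to $1$ for $z\le\frac12H^{-3}$ and supported in $z\le H^{-3}$. By Lemma 3.3(c), the new source is supported in $I$ and is polynomially bounded. Variation of constants gives (4.1) on $I$. Lemma 3.3(c) extends it to the horizon, and (3.4) and (4.3) extend it to infinity.

Finally, let $\alpha$ be real, with no condition on $D$. The zeros of $D$ in the $\alpha$-plane are a distance $d$ apart, and we may assume $\gamma_0<d/4$. Then $|D|\gtrsim1$ on one of the circles of radius $\gamma_0$ or $\gamma_0/2$ about $\alpha$. The enclosed disc is admissible with $C_0$ replaced by $C_0+1$. Lemma 3.4 and the maximum principle complete the proof. ∎

## 5. Convergent expansions at low frequency

Fix a small $\epsilon$, and then a sufficiently small $\omega_0\le\epsilon^3$. For $|\omega|\le\omega_0$, we have $\mathcal A+2am\omega=-\eth\eth'+O(|\omega|)$. The eigenvalues $\Lambda_{\ell m}(\omega)$ are therefore simple and holomorphic, with uniformly bounded projections [K].

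In this section $\alpha=am$, $\Lambda=\Lambda_{\ell m}(\omega)$ and $L=\ell+\frac12$. Then $F_0=L^2+O(|\omega|)$, and the triple is admissible for $\omega\neq0$ and $|\arg\sigma|\leq2\pi$.

At $\omega=0$, (3.5) has $\mathsf d_n=(n-s-\ell)(n-s+\ell+1)$. It gives a polynomial solution of degree $\ell+s$, and a second solution $z^{s-\ell-1}(1+O(z^{-1}))$ that is single-valued near infinity. We call the second one *decaying*. The solution $u_-$ is a nonzero multiple of the polynomial. Indeed, if $D=0$, then $s\geq1$ is an integer and $\mathsf p$ is a nonzero multiple of $\mathsf d_0\cdots\mathsf d_{s-1}\ne0$.

### 5.1. Monodromy

Represent a solution by its Cauchy data at $x=X:=\epsilon^{-1}\sqrt{2L}$, in the form
$$\mathbf y=\tfrac12\big(\tilde y-L^{-1}x\tilde y',\ \tilde y+L^{-1}x\tilde y'\big).$$
Let $\mathcal M$ be the matrix of the continuation $y(x)\mapsto y(e^{2\pi i}x)$.

By (3.2) and (3.3), $|F-L^2|\lesssim\epsilon L$ on $|x|=X$. Along $x=Xe^{it}$, the equation therefore reads
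$$\partial_t\mathbf y=i\big(\operatorname{diag}(-L,L)+O(\epsilon)\big)\mathbf y.$$
Since $2L$ is an integer and $\det\mathcal M=1$, we obtain
$$\mathcal M=(-1)^{2\ell}e^{2\pi iB(\sigma)},\qquad\operatorname{tr}B=0,\qquad\|B\|\lesssim\epsilon,$$
with $B$ holomorphic. The two solutions at $\omega=0$ show that $B(0)=0$. Schwarz's lemma then gives $\|B\|\lesssim\epsilon|\sigma|/\omega_0$, uniformly in $\ell,m$.

Write $\lambda=\log(\sigma/\omega_0)$ and $\delta^2=-\det B$. Then
$$e^{\lambda B}=\cosh(\delta\lambda)+\delta^{-1}\sinh(\delta\lambda)\,B.\tag{5.1}$$

**Lemma 5.1.** There are a holomorphic vector $\mathbf e(\sigma)=(1,O(\epsilon))$ and a nowhere vanishing holomorphic function $\mathfrak n(\sigma)$ on $|\sigma|<\omega_0$ such that
$$\mathbf y_+=\sigma^{-\ell}\,\mathfrak n\,e^{\lambda B}\mathbf e.\tag{5.2}$$
The vector $\mathbf e(0)$ represents the decaying solution. Moreover, for a holomorphic function $\beta$,
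$$B\mathbf e=-\beta\mathbf e+O(\sigma^{2\ell+2}).\tag{5.3}$$

*Proof.* Since $y_+=Y(\sigma x)$, continuation in $\sigma$ around $0$ multiplies $\mathbf y_+$ by $\mathcal M$. Thus $\sigma^\ell e^{-\lambda B}\mathbf y_+$ is single-valued. For $|\arg\sigma|\le\pi$ we have $\|\lambda B\|\lesssim\epsilon$. By Lemma 4.4, this vector equals $\mathfrak n\,(1,O(\epsilon))$ with $\mathfrak n\ne0$. The singularity of the bounded vector $\mathbf e$ at $0$ is removable.

For fixed $\ell$ and small $\sigma$, apply Lemma 4.4 with an $\epsilon'$ satisfying $C\epsilon'L<\frac12$. At $|\zeta|=\epsilon'L$, the value $|Y|$ stays bounded above and below as $\sigma\to0$. Integrating inwards gives $|\sigma|^{1/2}\lesssim|\mathfrak n|\lesssim|\sigma|^{-1/2}$. Hence $\mathfrak n$ and $1/\mathfrak n$ both extend holomorphically to $0$. The same bound on the logarithmic derivative identifies $\mathbf e(0)$.

At $\omega=0$, $Y$ is the terminating Whittaker series
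$$e^{-\zeta}\zeta^{-s}\sum_{k=0}^{\ell-s}\frac{(\ell+s+1)_k(s-\ell)_k}{k!\,(-2\zeta)^k}.$$
The $\zeta$-Wronskian of $Y(\zeta)$ and $Y(e^{2\pi i}\zeta)$ is therefore $O(\sigma)$, and their $x$-Wronskian is $O(\sigma^2)$. By (5.2),
$$\det(e^{2\pi iB}\mathbf e,\mathbf e)=O(\sigma^{2\ell+2}).\tag{5.4}$$
Together with (5.1), this gives (5.3). ∎

**Lemma 5.2.** For all $\ell$, one has $B\mathbf e=O(\sigma^2)$ and $\delta^2=O(\sigma^4)$. If $\ell\ge1$ and $\mathsf l=\ell(\ell+1)$, then
$$\beta=b_\ell M^2\sigma^2+O(\sigma^3),\qquad(2\ell+1)b_\ell=8+\frac{2s^2}{\mathsf l}-\frac{2(\mathsf l+s^2-1)(\mathsf l-3s^2)}{\mathsf l(4\mathsf l-3)}.\tag{5.5}$$

The value (5.5) agrees with the expansion of the renormalized angular momentum in [MST].

*Proof.* **Step 1. The case $\ell\ge\frac12$.** Let $y_{\mathbf e}$ be the solution with data $\mathfrak n\mathbf e$. The function
$$U=x^\ell\,(e^{-B\log x}y_{\mathbf e})(x)=\sum_kc_k(\sigma)x^k$$
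is single-valued in $x$ and holomorphic at $\sigma=0$.

By (5.1) and (5.2), $U$ is also a combination of $\zeta^\ell Y(\zeta)$ and $\zeta^\ell Y(e^{2\pi i}\zeta)$, with coefficients holomorphic in $(\sigma,\log\zeta)$. It is thus holomorphic at $\sigma=0$ for fixed $\zeta$ as well. Consequently $c_k=O(\sigma^k)$ for $k\ge0$. Since $c_0(0)\ne0$, we may divide by $c_0$.

By (5.3), $x^{-\mathcal L}U$ with $\mathcal L=L+\beta$ solves the equation for $\tilde y$ modulo $\sigma^{2\ell+2}$. To this order,
$$c_k=g_k\sum_{j\ne0}F_jc_{k-j}\quad(k\neq0),\qquad\mathcal L^2-F_0=\sum_{j\ne0}F_jc_{-j},\qquad g_k=\frac1{(k-\mathcal L)^2-F_0}.$$
We use the first relation only where $g_k$ is regular. This holds for $k=\pm1$, and also for $k=\pm2$ if $\ell\ge1$. Eliminating $c_{\pm1}$ and $c_{\pm2}$ gives, modulo $\sigma^3$,
$$
\begin{aligned}
\mathcal L^2-F_0={}&F_1F_{-1}(g_1+g_{-1})+F_2F_{-2}(g_2+g_{-2})+F_1^2F_{-1}^2(g_1^2g_2+g_{-1}^2g_{-2})\\
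&+(F_1^2F_{-2}+F_2F_{-1}^2)(g_1g_2+g_1g_{-1}+g_{-1}g_{-2}).
\end{aligned}\tag{5.6}
$$
For $\ell=\frac12$ we work modulo $\sigma^2$ throughout and keep only the first term.

Equation (5.6) is even in $\mathcal L$ and determines $\beta$ to the stated order. By (3.3), it depends to this order only on $a\omega$ and $M^2\omega^2$. The contributions of these two quantities can therefore be computed separately.

When $M=0$, the substitution $x=-ia\cos\theta$ turns (3.2) into the angular equation for $\sin\theta\,S_{\ell m}$. The coefficient of $\omega^n$ in $S_{\ell m}$ contains only harmonics of degree at most $\ell+n$. This gives a solution of the recursion with $\mathcal L=-L$. By evenness, the contribution of $a\omega$ to $\beta$ vanishes.

When $a=0$, we have $F_0=L^2-8M^2\omega^2$ and, modulo $\omega^3$,
$$F_1F_{-1}=4s^2M^2\omega^2,\qquad F_2F_{-2}=-(\mathsf l+s^2-1)M^2\omega^2,\qquad F_1^2F_{-2}=4s^2F_2F_{-2}.$$
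At $\omega=0$, the three factors multiplying these in (5.6) are
$$-\frac1{2\mathsf l},\qquad-\frac2{4\mathsf l-3},\qquad\frac3{2\mathsf l(4\mathsf l-3)}.$$
This proves (5.5), and it gives $\beta=O(\sigma^2)$ for $\ell=\frac12$. Finally, (5.3) and $B(0)=0$ give $\delta^2=\beta^2+O(\sigma^{2\ell+3})$.

**Step 2. The case $\ell=0$.** Here $\phi=\Delta^{-1/2}y$ solves $(\Delta\phi')'=\sigma^2\mathsf V\phi+O(\sigma^4)$, where
$$\mathsf V=\frac{(r^2+a^2)^2}\Delta-\frac23a^2=x^2+4Mx+\Big(8M^2-d^2-\frac23a^2\Big)+\frac{8M^3}x+\cdots.$$
The solutions at $\sigma=0$ are $\phi_1=1$ and $\phi_2=\int_r^\infty\Delta^{-1}=x^{-1}+\frac13d^2x^{-3}+\cdots$.

Let $[\,\cdot\,]$ denote the coefficient of $x^{-1}$. Variation of constants around the circle gives $B=\sigma^2B_2+O(\sigma^4)$, with $B_2\phi=[\mathsf V\phi_2\phi]\phi_1-[\mathsf V\phi]\phi_2$. Thus
$$B_2\phi_1=\tfrac{22}3M^2\phi_1-8M^3\phi_2,\qquad B_2\phi_2=4M\phi_1-\tfrac{22}3M^2\phi_2,\qquad-\det B_2=\big(\tfrac{14}3M^2\big)^2.\tag{5.7}$$
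This proves the lemma. ∎

### 5.2. The jump across the cut

Put $\xi=\sigma^2\lambda$. Lemma 5.2 and Schwarz's lemma give
$$|B\mathbf e|\lesssim\epsilon|\sigma/\omega_0|^2,\qquad|\delta^2|\lesssim\epsilon^2|\sigma/\omega_0|^4.$$
By (5.1), $\mathbf e_\lambda:=e^{\lambda B}\mathbf e$ is therefore holomorphic in the independent variables $(\sigma,\xi)$. It equals $(1,0)+O(\epsilon)$ for $|\xi|\le\omega_0^2$. Define
$$\mathcal W(\sigma,\xi)=\det(\mathbf y_-,\mathbf e_\lambda).$$

**Lemma 5.3.** After a holomorphic renormalization of $u_-$, one has $|\mathcal W|\sim1$ on a bidisc about $0$, uniformly in $\ell,m$. If $\ell=\mathfrak s\ne\frac12$, then
$$\mathcal W(0,0)^2/\mathcal W(0,\xi)^2=G_{\mathfrak s}(M^2\xi).\tag{5.8}$$

*Proof.* For large $\ell$, (4.4) with $\bar\omega=0$ shows that $V=x\tilde y_-'/\tilde y_-$ equals $L(1+O(\epsilon))$ at $x=\epsilon^{-1}$. The equation $xV'=F-V^2$ preserves this up to $X$. We can thus normalize $\mathbf y_-=(O(\epsilon),1)$, which gives $|\mathcal W|\sim1$.

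For each of the finitely many other modes, $\mathcal W(0,0)\ne0$, because the polynomial and decaying solutions are independent. We shrink the bidisc accordingly.

If $\ell=\mathfrak s\ge1$, then $\mathbf e_\lambda=e^{-b_{\mathfrak s}M^2\xi}\mathbf e(0)$ at $\sigma=0$. By (5.5),
$$b_{\mathfrak s}=\frac{2(12\mathfrak s^2+24\mathfrak s+11)}{(\mathfrak s+1)(2\mathfrak s+1)(2\mathfrak s+3)},$$
which gives (5.8). If $\ell=0$, then $\mathcal W(0,\xi)$ is proportional to the $\phi_2$-component of $e^{\xi B_2}\phi_2$, and (5.7) gives (5.8). ∎

Choose $\omega_1$ so that $(\sigma,\sigma^2\lambda)$ lies in this bidisc whenever $|\sigma|\le\omega_1$ and $|\arg\sigma|\le2\pi$. For such $\sigma$, let $\hat\psi_{\ell m}$ be $\mathcal G$ applied to the $(\ell,m)$ spheroidal component of $\hat f$.

**Proposition 5.4.** Each $\hat\psi_{\ell m}$ is bounded as $\sigma\to0$ on bounded ranges of $r$, and
$$\frac i{2\pi}\big(\hat\psi_{\ell m}(\nu e^{i\pi})-\hat\psi_{\ell m}(\nu e^{-i\pi})\big)=\nu^{2\ell+2}\,\mathbb Q_{\ell m}(\nu,\nu^2\log\nu)\,u_{\ell m}S_{\ell m}e^{im\tilde\phi}.\tag{5.9}$$
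For $r\le R$, the sum of (5.9) over $\ell,m$ converges uniformly to $\nu^{2\mathfrak s+2}\mathcal F(\nu,\nu^2\log\nu)$. The corresponding jump of $\lim_{r\to\infty}re^{-i\omega h}\sum\hat\psi_{\ell m}$ is $\nu^{\mathfrak s-s+1}\mathcal F^{\mathcal I}(\nu,\nu\log\nu)$.

The functions $\mathbb Q_{\ell m}$, $\mathcal F$ and $\mathcal F^{\mathcal I}$ are bounded and holomorphic on a bidisc that depends only on $M,a,s$. If $\mathfrak s\ne\frac12$, then
$$\mathcal F(0,\xi)=\mathcal F(0,0)\,G_{\mathfrak s}(M^2\xi).\tag{5.10}$$

*Proof.* Apply Lemma 3.4 with $u_*$ the solution with data $\mathbf e$. This gives a solution $U_0$ of the inhomogeneous radial equation that is holomorphic at $\sigma=0$ and equals $A_0(\sigma)u_*$ for $r>R$.

The outgoing solution is $U_0+C_\lambda u_-$, where $A_0\mathbf e+C_\lambda\mathbf y_-=A_\lambda\mathbf e_\lambda$. It is bounded as $\sigma\to0$, by Lemma 5.3. Taking determinants gives
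$$A_\lambda=\frac{A_0\det(\mathbf y_-,\mathbf e)}{\mathcal W(\sigma,\sigma^2\lambda)},\qquad C_{\lambda+2\pi i}-C_\lambda=\frac{A_0\det(\mathbf y_-,\mathbf e)\det(e^{2\pi iB}\mathbf e,\mathbf e)}{\mathcal W(\sigma,\sigma^2\lambda)\,\mathcal W(\sigma,\sigma^2(\lambda+2\pi i))}.\tag{5.11}$$
The last numerator is holomorphic in $\sigma$, and it is $O(\sigma^{2\ell+2})$ by (5.4). This proves (5.9), with $u_{\ell m}=u_-|_{\sigma=-\nu}$.

To sum the modes, multiply this numerator by $u_-S_{\ell m}$. On $|\sigma|=\omega_1$, the product is bounded by a constant times the sum of $|\hat\psi_{\ell m}|$ on two consecutive sheets. By Proposition 4.2 and the smoothness of $f$, it is $O((\ell+1)^{-n})$ for every $n$, uniformly for $r\le R$.

The maximum principle gives the same bound inside the disc after division by $\sigma^{2\mathfrak s+2}$. Summation defines $\mathcal F$. Only $\ell=\mathfrak s$ contributes to $\mathcal F(0,\xi)$, so (5.8) gives (5.10).

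At infinity, $\lim re^{-i\omega h}u_+$ is $\sigma^\eta$ times a holomorphic function, and $\eta=-2M\sigma-s$. By (5.2) and (5.11),
$$\lim_{r\to\infty}re^{-i\omega h}\hat\psi_{\ell m}=\sigma^{\ell-s}e^{-2M\sigma\log\sigma}\,k_{\ell m}(\sigma,\theta,\tilde\phi)/\mathcal W,$$
with $k_{\ell m}$ holomorphic in $\sigma$. The same maximum principle argument, now with the global form of (4.1), shows that the sum is $\sigma^{\mathfrak s-s}$ times a holomorphic function of $(\sigma,\sigma\log\sigma)$. The second variable jumps by $-2\pi i\nu$ across the cut, which supplies one more factor of $\nu$. ∎

## 6. Global asymptotics of the spin $s$ component

We now prove Theorem 1.1.

### 6.1. Continuation to a strip

Let $\gamma\ll\omega_1$, and consider first $|\Re\omega|\ge\omega_1/2$ and $|\Im\omega|\le2\gamma$. Choose
$$\varkappa=C\gamma(1+|\omega|+|m|)\ge4\|\mathcal A(\omega)-\mathcal A(\Re\omega)\|.$$
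Let $\mathcal U$ be the union of the discs of radius $\varkappa$ about the eigenvalues of the self-adjoint operator $\mathcal A(\Re\omega)$. Its components $\mathcal U_i$ are bounded, because the eigenvalue gaps tend to infinity. Outside $\mathcal U$ we have $\|(\Lambda-\mathcal A(\omega))^{-1}\|\le2/\varkappa$.

By (3.1), every $\Lambda\in\overline{\mathcal U}$ gives an admissible triple $(\omega,am,\Lambda)$ with $|m|\lesssim H$, provided $\gamma$ is small. Proposition 4.2 gives $W\ne0$ for large $H$. For bounded $H$, Theorem 3.5 and compactness give $W\ne0$ after decreasing $\gamma$. This choice of $\gamma$ depends only on $M,a,s$. Define
$$u_m=\sum_i\frac1{2\pi i}\oint_{\partial\mathcal U_i}\mathcal G(\omega,am,\Lambda)(\Lambda-\mathcal A)^{-1}\hat f_m\,d\Lambda.\tag{6.1}$$

Let $\Lambda_*=C(1+|\omega|+|m|)^2$ with $C$ large. By Cauchy's theorem, inserting $(\Lambda+\Lambda_*)^{-k}(\mathcal A+\Lambda_*)^k$ leaves each integral unchanged. On the $\ell$-th disc, $|\Lambda+\Lambda_*|\gtrsim\ell^2+H^2$. Taking $k$ large and using (4.1) and elliptic regularity on spheres, we obtain
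$$\sup_{r\ge r_+,\,\theta}|re^{-i\omega h}u_m|\le C_n(1+|\omega|+|m|)^{-n}\qquad\text{for all }n.\tag{6.2}$$
Triples with bounded $H$ are covered by continuity. The contours can be held fixed under small changes of $\omega$, so $u_m$ is holomorphic.

For $|\omega|\le\omega_1$, put $u_m=\sum_\ell\hat\psi_{\ell m}$. This agrees with (6.1) on the overlap, by the residue theorem. It satisfies (6.2) for $|\omega|\ge\gamma$ and $|\arg\sigma|\le\pi$.

We claim that $u_m=\hat\psi_m$ when $\Im\omega>0$. Let $\Pi$ be the finite-rank spectral projection of $\mathcal A$ belonging to one summand. This summand and $\Pi\hat\psi_m$ solve the same radial system. Both are smooth at $r_+$ and decay exponentially at infinity, and the latter property forces a scalar solution to be proportional to $u_+$.

In a Jordan basis the system is triangular, so $W\ne0$ shows that the two agree. The projections sum strongly to the identity, because $\mathcal A$ is a bounded perturbation of a self-adjoint operator whose gaps tend to infinity [K, Section V.4]. This proves the claim.

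### 6.2. Proof of the global estimate

Start from
$$\psi=\frac1{2\pi}\sum_m\int_{\Im\omega=\gamma}e^{-i\omega v}u_m\,d\omega.$$
Deform the contour to the two halves of the line $\Im\omega=-\gamma$, joined by the circle $|\omega|=\gamma$. Since $v=\tau+h$, (6.2) bounds the contribution of the half-lines, and of their time derivatives, by $Cr^{-1}e^{-\gamma\tau}$.

The circle runs from $\arg\sigma=\pi$ to $\arg\sigma=-\pi$. By Proposition 5.4, it collapses onto the cut and gives (1.3). This proves part 1.

By (6.2), we may also take the limit of $r\psi$ as $r\to\infty$ before collapsing the circle. Up to $O(e^{-\gamma\tau})$, both $\psi|_{r\le R}$ and $r\psi|_{\mathcal I^+}$ therefore have the form
$$\int_0^\gamma e^{-\nu\tau}\nu^{p_0}\mathcal K(\nu,\nu^{p_1}\log\nu)\,d\nu.\tag{6.3}$$
In the first case $(p_0,p_1)=(2\mathfrak s+2,2)$ and $\mathcal K=e^{-\nu h}\mathcal F$. In the second, $(p_0,p_1)=(\mathfrak s-s+1,1)$ and $\mathcal K=\mathcal F^{\mathcal I}$.

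### 6.3. Truncation of the series

Let $\varepsilon_0\le1$ be a radius for the bidisc in Proposition 5.4. The Taylor coefficients of $\mathcal K$ satisfy $|\mathcal K_{ik}|\le C\varepsilon_0^{-i-k}$. Put
$$\mathcal K_n(\nu)=\nu^n\sum_{k\le n/p_1}\mathcal K_{n-p_1k,\,k}\log^k\nu,\qquad\mathfrak b(\nu)=\varepsilon_0^{-1}\nu(1+|\log\nu|).$$
Then $|\mathcal K_n|\le C\mathfrak b^n$ for all $\nu>0$. Rescaling $\nu$ by $\tau$ shows that
$$\int_0^\infty e^{-\nu\tau}\nu^{p_0}\mathcal K_n(\nu)\,d\nu=\tau^{-p_0-1-n}\,\mathsf P_n(\log\tau),\qquad\deg\mathsf P_n\le n/p_1.\tag{6.4}$$
This defines the polynomials in both series (1.4).

Decrease $\gamma$ so that $\mathfrak b\le\frac12$ on $(0,\gamma]$, and choose $A$ with $\mathfrak b(\nu)\le e^{A\nu}$ for $\nu\ge\gamma$. Let $N\le\tau/(2A)$. The $j$-th derivative of the difference between (6.3) and the first $N$ terms (6.4) is at most
$$C\int_0^\gamma e^{-\nu\tau}\nu^{p_0+j}\mathfrak b^N\,d\nu+CN\int_\gamma^\infty e^{-\nu\tau/2}\nu^{p_0+j}\,d\nu.$$

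For fixed $N$ this is $O(\tau^{-p_0-1-j-N}\log^N\tau)$, which proves (1.4). It is also at most $C(2^{-N}+Ne^{-\gamma\tau/2})$, with $C$ independent of $N$. Taking $c_*=\min\{1/(2A),\gamma/4\}$ proves part 2.

### 6.4. Leading logarithms and divergence

By (6.4), the coefficient of $\log^k\tau$ in $\mathsf P_{2k}$ is $(-1)^k(2\mathfrak s+2+2k)!\,\mathcal K_{0k}$. Together with (5.10), this gives (1.5). We also have
$$G_0(\xi)=\frac{49}{81}\sum_{n\ge0}(n+1)\Big(\frac29\Big)^ne^{28(n+1)\xi/3}$$
near $\xi=0$. Hence $G_{\mathfrak s}^{(k)}(0)\ge c^k$ for some $c>0$, for each $\mathfrak s\ne\frac12$. Where $\mathsf P_0\ne0$, the leading coefficient of $\mathsf P_{2k}$ therefore has modulus at least $k!\,(cM^2)^k|\mathsf P_0|$.

By Pólya's inequality, the real set on which a monic polynomial of degree $k$ has modulus at most $\epsilon^k$ has measure at most $4\epsilon$. On a bounded interval of $\tau\geq1$, the set where the $2k$-th term of the series has modulus at most $1$ thus has measure $O((k!)^{-1/k})$. A point of convergence belongs to all but finitely many of these sets, so such points form a null set. This proves part 3 and completes the proof of Theorem 1.1. ∎
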